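\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\RR}{\mathcal R}
\newcommand{\GG}{\mathbf G}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\Res}{Res}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\numberwithin{equation}{section}

\title{A capacity formula for the exponential type of a measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The exponential type of a finite positive measure $\mu$ on the line is the infimum of the lengths of frequency intervals whose exponentials span $L^2(\mu)$. We compute it by one explicit series of Wiener type. The terms of the series are selected by logarithmic capacities of finite unions of arcs, which are read off from the masses that $\mu$ gives to small intervals. Unlike the known formulas, this one involves no search for a weight, a sequence or a partition. We obtain the same formula for the gap problem and for Bernstein weights, give a version with Toeplitz determinants, and answer a question of Poltoratski on measures of infinite type.
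\end{abstract}

\maketitle

\section{Introduction}

\subsection{The type problem}
For $a>0$ let $\EE_a=\{e^{isx}:0\le s\le a\}$. The \emph{exponential type} of a finite positive Borel measure $\mu$ on $\R$ is
$$T_\mu=\inf\{a:\ \EE_a\text{ is complete in }L^2(\mu)\}.$$
Throughout, $\inf\emptyset=\infty$ and $\sup\emptyset=0$. The problem of computing $T_\mu$ goes back to Kolmogorov, Krein and Wiener. For its role in prediction theory and in spectral theory see \cite{DM,BS}.

\subsection{Other norms and the gap problem}
Replacing $L^2(\mu)$ by $L^q(\mu)$, $0<q<\infty$, defines a number $T^{(q)}_\mu$. For $q\ge1$ this is the quantity $\GG^p_\mu$ of \cite{TYPE}, where $1/p+1/q=1$.

Write $\hat\nu(t)=\int e^{itx}d\nu(x)$. For a Borel function $W:\R\to[1,\infty]$ put
$$T_W=\sup\Big\{a:\ \exists\,\nu\ne0,\ \int W\,d|\nu|<\infty,\ \hat\nu=0\text{ on }[0,a]\Big\}.$$
Finding $T_W$ is the dual form of Bernstein's problem on weighted uniform approximation by exponentials. If $W=1$ on a closed set $X$ and $W=\infty$ elsewhere, then $T_W$ is the length $\GG_X$ sought in the gap problem.

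\subsection{Known formulas}
Krein's theorem gives a class of measures of infinite type, and Beurling's gap theorem a class of measures of type zero; see Section~\ref{classical}. For separated sets, Mitkovski and Poltoratski \cite{MP} expressed $\GG_X$ through the interior Beurling--Malliavin density; another proof is in \cite{BBU}. Borichev and Sodin \cite{BS} proved that the type survives exponentially small perturbations.

The general results are due to Poltoratski. They use the $d$-uniform sequences introduced in \cite{GAP}, whose definition is recalled in Section~\ref{uniform}. By \cite{GAP}, $\GG_X/2\pi$ is the supremum of those $d$ for which $X$ contains such a sequence. The main theorem of \cite{TYPE}, in the normalization of \cite{FR}, states that for $1\le q<\infty$ the inequality $T^{(q)}_\mu\ge2\pi a$ is equivalent to the following. For every $d<a$ and every lower semicontinuous $W\ge1$ in $L^1(\mu)$ tending to infinity, there is a $d$-uniform sequence $\{\lambda_n\}\subset\supp\mu$ with
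\begin{equation}\label{old}
\sum\frac{\log W(\lambda_n)}{1+\lambda_n^2}<\infty .
\end{equation}
The analogue for $T_W$ is in \cite{CBMS}, and \cite{LEC} is a recent exposition.

Later the weight was removed for measures of finite type. Let $\lambda_n^*$ be the closed interval centered at $\lambda_n$ whose length is a third of the distance from $\lambda_n$ to the other points. By \cite[Theorem 3]{FR}, if $T_\mu<\infty$ then
\begin{equation}\label{star}
T_\mu=2\pi\sup\Big\{d:\ \sum\frac{\log\mu(\lambda_n^*)}{1+n^2}>-\infty\text{ for some $d$-uniform }\{\lambda_n\}\Big\},
\end{equation}
and a positive supremum is attained. Whether \eqref{star} holds when $T_\mu=\infty$ is posed there as an open problem.

Each of these general formulas requires a search. A lower bound for the type needs a suitable sequence and a suitable partition of the line. An upper bound needs a proof that none exists.

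\subsection{Approach and goals}
We remove the search. Theorem~\ref{main} attaches to every interval one number, a logarithmic capacity. It recovers $T_\mu$ from the convergence of a single series over dyadic intervals. It also shows that every strict upper bound for $T_\mu$ is certified by a long sequence of intervals, as in the Beurling--Malliavin theory \cite{BM2}. Theorem~\ref{bern} does the same for $T_W$ and $\GG_X$, and Theorem~\ref{toep} replaces capacities by Toeplitz determinants. Theorem~\ref{cells} proves \eqref{star} for all $\mu$.

Like the earlier formulas, ours do not decide whether $\EE_a$ is complete at the single value $a=T_\mu$. Proposition~\ref{crit} shows that the data entering our series cannot decide this.

The proofs of Theorems \ref{main}--\ref{toep} do not use the results of \cite{GAP,TYPE,FR}. Their one deep ingredient is the Beurling--Malliavin multiplier theorem. Several ideas come from elsewhere.
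\begin{itemize}
\item Logarithmic energy on short partitions was brought into the subject in \cite{GAP}.
\item Capacities of the sets where a measure is not too small govern $n$-th root asymptotics of orthogonal polynomials \cite[Chapter 4]{ST}. Borichev, Kononova and Sodin \cite{BKS} related them to super-exponentially small Szeg\H o minima, up to constant factors in the degree.
\item Periodizations of spectral measures appear in \cite{PZ}.
\item Combining local smoothing of point masses with H\"ormander's estimate is a method from interpolation theory \cite{BO,OS}.
\item The passage from $L^q(\mu)$ to a weight is Bakan's \cite{Bakan}.
\end{itemize}

\subsection{Contents}
Section~\ref{prelim} gives definitions and the results that we quote. The theorems are stated in Section~\ref{results}. Section~\ref{classical} contains applications and the example at the critical length. Sections~\ref{aux} and~\ref{proofs} contain the lemmas and the proofs of the theorems.

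\section{Preliminaries}\label{prelim}

\subsection{Families of intervals}
The letter $I$ denotes an interval $[u,u+L)$ with $L=|I|\ge1$. It is \emph{dyadic} if $L\in\{1,2,4,\dots\}$ and $u\in L\Z$. Put
$$d\Pi=\frac{dx}{1+x^2},\qquad s(I)=\frac{|I|^2}{1+\dist^2(0,I)}.$$
A sequence of disjoint intervals is \emph{long} if $\sum s(I_n)=\infty$, and \emph{short} otherwise. For a family $\FF$ of intervals let
$$S(\FF)=\sum_{I\in\FF,\ I\text{ dyadic}}s(I).$$

Two auxiliary notions are convenient. The family $\FF$ is \emph{thin} if there is $\omega\ge0$ in $L^1(\Pi)$ with $\int_I\omega\,dx\ge|I|^2$ for all $I\in\FF$. It is \emph{negligible} if $S(\FF')<\infty$, where
$$\FF'=\{I\in\FF:\ I\text{ is dyadic and }|I|\le\dist(0,I)\}.$$
Both properties pass to subfamilies and to finite unions. A family of intervals of bounded length is thin.

\begin{lem}\label{thin}
If $\FF$ is thin, then $S(\FF)<\infty$ and $\FF$ contains no long sequence. Either of these two conclusions implies that $\FF$ is negligible.
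\end{lem}

\begin{proof}
Let $\FF$ be thin. Since $\int_{-R}^R\omega\,dx=o(R^2)$, the intervals of $\FF$ with $\dist(0,I)\le|I|$ lie in a fixed bounded set. The other ones satisfy $s(I)\le4\int_I\omega\,d\Pi$. So all disjoint sequences in $\FF$ are short.

It also follows that every dyadic member of $\FF$ lies in a maximal one. The maximal ones are disjoint, and the dyadic subintervals of a dyadic $I$ contribute at most $2s(I)$ in total. Hence $S(\FF)<\infty$.

For any $\FF$, every member of $\FF'$ lies in a maximal member of $\FF'$. The same summation proves the second assertion.
\end{proof}

\subsection{Heavy cells and capacity}
For a compact $E\subset\C$, the logarithmic capacity is defined by
$$\log\frac1{\capa E}=\min_\alpha\iint\log\frac1{|z-w|}\,d\alpha(z)\,d\alpha(w),$$
where $\alpha$ runs over probability measures on $E$, and $\capa\emptyset=0$. If $\capa E>0$, the minimizer is called the equilibrium measure. By Frostman's theorem it satisfies $\int\log|z-w|\,d\alpha(z)\ge\log\capa E$ for all $w\in\C$; see \cite[Chapter 3]{Ran}.

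\medskip\noindent\textbf{Main definition.}
Divide an interval $I$ of length $L$ into $\lceil e^L\rceil$ equal half-open \emph{cells}. A cell $J$ is \emph{heavy} for $\mu$ if $\mu(J)\ge e^{-2L}$. Wrap $I$ onto the unit circle $\T$ by $x\mapsto e^{2\pi ix/L}$. The closures of the images of heavy cells are the \emph{heavy arcs}, and $E_\mu(I)$ is their union.

For a function $W$, a cell $J$ is heavy if $\inf_JW\le e^L$. This defines $E_W(I)$ in the same way.

\medskip
Every heavy arc has length $h=2\pi/\lceil e^L\rceil$, and $e^{-L}\le h\le2\pi e^{-L}$.

\medskip\noindent\textbf{Example.}
A union of $m$ equally spaced arcs of length $h$ has capacity $(\sin(mh/4))^{1/m}$. For $m\sim dL$ this tends to $e^{-1/d}$ as $L\to\infty$. So the inequality $\capa E_\mu(I)<e^{-1/d}$ says, roughly, that $\mu$ is poorer on $I$ than an arithmetic progression of density $d$.

\subsection{Uniform sequences}\label{uniform}
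Following \cite{GAP}, a discrete sequence $\Lambda\subset\R$ is \emph{$d$-uniform} if there is a short partition $\{I_k\}$ of $\R$, with $|I_k|\to\infty$, for which the numbers $m_k=\#(\Lambda\cap I_k)$ satisfy $m_k=(d+o(1))|I_k|$ and
$$\sum_k\frac{1}{1+\dist^2(0,I_k)}\Big(m_k^2\log|I_k|-\sum_{\lambda\ne\lambda'\in\Lambda\cap I_k}\log|\lambda-\lambda'|\Big)<\infty .$$

\subsection{Entire functions}
We write $z=x+iy$. Let $f$ be an entire function of exponential type at most $\sigma$, bounded on $\R$. It satisfies Bernstein's inequality $\sup_\R|f'|\le\sigma\sup_\R|f|$, and
\begin{equation}\label{poisson}
\log|f(z)|\le\sigma|y|+\frac1\pi\int\frac{|y|\log|f(t)|}{(x-t)^2+y^2}\,dt,\qquad y\neq0 .
\end{equation}
In particular $|f(z)|\le e^{\sigma|y|}\sup_\R|f|$; see \cite{Koosis}. A polynomial $P$ of degree $n$ satisfies $|P'|\le n\max_\T|P|$ in the closed unit disc. If $P$ is monic, then $\max_\T|P|\ge1$.

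We quote two further results.

\medskip\noindent\textbf{Multiplier theorem} (\cite{BM1}; see also \cite{MNH}). \emph{If $\Omega\ge0$ is Lipschitz on $\R$ and $\Omega\in L^1(\Pi)$, then for each $\varepsilon>0$ there is an entire $B\not\equiv0$ of exponential type at most $\varepsilon$ with $|B|\le e^{-\Omega}$ on $\R$.}

\medskip\noindent\textbf{H\"ormander's theorem} (\cite[Theorem 4.4.4]{Hor}). \emph{If $v$ is continuous and subharmonic in $\C$, then there is an entire $G\not\equiv0$ with $\int_\C|G|^2e^{-2v}(1+|z|^2)^{-3}\,dx\,dy<\infty$.}

\section{Main results}\label{results}

\subsection{Main theorem}

\begin{thm}\label{main}
Let $\mu$ be a finite positive measure on $\R$. For $d>0$ put
$$\FF_d=\{I:\ \capa E_\mu(I)<e^{-1/d}\}.$$
\begin{enumerate}
\item[(i)] If $2\pi d<T_\mu$, then $S(\FF_d)<\infty$ and $\FF_d$ contains no long sequence.
\item[(ii)] If $2\pi d>T_\mu$, then $S(\FF_d)=\infty$ and $\FF_d$ contains a long sequence.
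\end{enumerate}
Thus
$$T_\mu=2\pi\sup\Bigg\{d>0:\sum_{\substack{I\text{ dyadic}\\ \capa E_\mu(I)<e^{-1/d}}}\frac{|I|^2}{1+\dist^2(0,I)}<\infty\Bigg\}.$$
Moreover, $T^{(q)}_\mu=T_\mu$ for all $0<q<\infty$.
\end{thm}

For $q\ge1$ the last assertion was proved in \cite{TYPE}.

\subsection{Bernstein weights and spectral gaps}

\begin{thm}\label{bern}
For every Borel $W:\R\to[1,\infty]$, assertions {\rm(i)} and {\rm(ii)} hold with $T_W$ and $E_W(I)$ in place of $T_\mu$ and $E_\mu(I)$. In particular they hold for $\GG_X$, the heavy cells being those that meet $X$.
\end{thm}

\subsection{Toeplitz determinants}
The type can also be found from finitely many Fourier coefficients of $\mu$ on each interval. Put
$$\Delta_n(I)=\det\Big[\int_Ie^{2\pi i(j-k)x/|I|}\,d\mu(x)\Big]_{j,k=0}^n .$$

\begin{thm}\label{toep}
Assertions {\rm(i)} and {\rm(ii)} of Theorem~\ref{main} also hold for the families
$$\FF_d=\big\{I:\ \Delta_{\lfloor d|I|\rfloor}(I)<e^{-|I|^2}\big\}.$$
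\end{thm}

For a polynomial $P$, let $P_I(x)=P(e^{2\pi ix/|I|})$ on $I$ and $P_I=0$ off $I$. Let $e_n(I)$ be the minimum of $\int|P_I|^2d\mu$ over monic $P$ of degree $n$. These Szeg\H o minima do not increase with $n$, as one sees by replacing $P(\zeta)$ with $\zeta P(\zeta)$. Gram's formula gives
\begin{equation}\label{gram}
\Delta_n(I)=e_0(I)\,e_1(I)\cdots e_n(I).
\end{equation}

\subsection{Uniform sequences and infinite type}

\begin{thm}\label{cells}
Let $0<2\pi d<T_\mu\le\infty$. There are disjoint intervals $J_n$, $n\in\Z$, with
$$\sum\frac{\log\mu(J_n)}{1+n^2}>-\infty,$$
such that every sequence of points $\lambda_n\in J_n$ is $d$-uniform and satisfies $J_n\subset\lambda_n^*$. Consequently \eqref{star} holds for every finite positive measure.
\end{thm}

This answers the question from \cite{FR}. It also strengthens the necessity part of the theorem of \cite{TYPE}, because one system of intervals now serves all weights. Indeed, each $J_n$ contains a point of $\supp\mu$ at which $W\le\mu(J_n)^{-1}\int W d\mu$, and these points satisfy \eqref{old}.

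\section{Classical results and further corollaries}\label{classical}

\subsection{Krein's theorem}
Suppose that $d\mu\ge w\,dx$, where $\log w\in L^1(\Pi)$. Write $\log^-t=\max(0,-\log t)$. A monic $P$ has $\int_I\log|P_I|\,dx\ge0$, so Jensen's inequality gives
$$e_n(I)\ge\exp\Big(-\frac1{|I|}\int_I\log^-w\,dx\Big).$$
By \eqref{gram}, the family in Theorem~\ref{toep} is thin for every $d$, with $\omega=(d+1)\log^-w$. Hence $T_\mu=\infty$, which is Krein's theorem.

\subsection{Beurling's gap theorem and a covering test}

\begin{cor}
Let $d,\gamma>0$ and let $\{I_n\}$ be a long sequence. Suppose that $\mu(I_n\setminus U_n)\le e^{-\gamma|I_n|}$, where $U_n$ is a union of at most $d|I_n|$ intervals of length at most $e^{-\gamma|I_n|}$. Then $T_\mu\le2\pi d$.
\end{cor}

When $\mu(I_n)=0$ we may take $U_n=\emptyset$ and any $d$. This is Beurling's theorem that long gaps in the support force $T_\mu=0$.

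\begin{proof}
Let $I=I_n$ and $L=|I|$. Take a polynomial $P$ with $\max_\T|P|=1$ whose zeros are the images on $\T$ of the centers of the intervals forming $U_n$. By Bernstein's inequality, $|P_I|\le\pi de^{-\gamma L}$ on $U_n$. So $\|P_I\|_{L^2(\mu)}<e^{-\gamma L/3}$ when $L$ is large. If $T_\mu>2\pi d$, Lemma~\ref{remez} below makes $\{I_n\}$ thin, contrary to Lemma~\ref{thin}.
\end{proof}

\subsection{The critical length}

\begin{prop}\label{crit}
There are measures $\mu_1,\mu_2$ of type $2\pi$ with $E_{\mu_1}(I)=E_{\mu_2}(I)$ for every dyadic $I$, such that $\EE_{2\pi}$ is complete in $L^2(\mu_2)$ but not in $L^2(\mu_1)$.
\end{prop}

\begin{proof}
Let $\nu$ be the measure on $X=\Z\cup\{\frac13,\frac23\}$ whose masses are the residues of $1/\big((z-\frac13)(z-\frac23)\sin\pi z\big)$. Integration over the circles $|z|=N+\frac12$ shows that $\hat\nu=0$ on $[-\pi,\pi]$.

If a finite measure on $X$ has this gap, comparison of its transform at $\pm\pi$ shows that its masses at $\frac13$ and $\frac23$ are opposite. Subtracting a multiple of $\nu$ leaves a measure on $\Z$ with the same gap, which must vanish. So, for positive summable $w$ and $\mu=\delta_{1/3}+\delta_{2/3}+\sum w(n)\delta_n$, the system $\EE_{2\pi}$ is incomplete in $L^2(\mu)$ exactly when
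\begin{equation}\label{wsum}
\sum_{n\ne0}\frac1{n^4w(n)}<\infty .
\end{equation}

Define $\mu_1$ by $w_1(n)=1/(1+n^2)$. Define $\mu_2$ by rounding $w_1(n)$ down to the nearest number $w_2(n)$ of the form $e^{-2^j}$, $j\ge1$. A cell contains at most one integer, and the thresholds $e^{-2|I|}$ of dyadic intervals have this same form. So both measures have the same heavy cells in all dyadic intervals.

Condition \eqref{wsum} holds for $w_1$. If $n$ is the first positive integer with $w_1(n)<e^{-2^j}$, then $w_2(n)\le w_1(n-1)^2$. Hence \eqref{wsum} fails for $w_2$. Finally $T_{\mu_2}\le2\pi\le T_{\mu_1}$, and the two types agree by Theorem~\ref{main}.
\end{proof}

\section{Proofs: auxiliary statements}\label{aux}

\subsection{The two settings}
We treat measures and weights together.
\begin{itemize}
\item[(M)] Fix $\mu$ and $1\le q<\infty$. Put $\|f\|=\|f\|_{L^q(\mu)}$, $T=T_\mu^{(q)}$ and $E(I)=E_\mu(I)$. The \emph{admissible} measures are $g\mu$ with $g\in L^p(\mu)$, $1/p+1/q=1$.
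\item[(W)] Fix $W$ and put $q=1$, $\|f\|=\sup_\R|f|/W$, $T=T_W$ and $E(I)=E_W(I)$. A measure $\nu$ is admissible if $\int Wd|\nu|<\infty$.
\end{itemize}
In both cases $T$ is the supremum of the lengths of the intervals on which $\hat\nu$ can vanish, for nonzero admissible $\nu$. Also $\int|f|\,d|\nu|\le C_\nu\|f\|$ for admissible $\nu$. If $J$ is a heavy cell of $I$, and $U$ is the union of the cells of $I$ that are not heavy, then
\begin{equation}\label{heavy}
\|\chi_J\|\ge e^{-2L},\qquad\|\chi_U\|\le2e^{-L/q}.
\end{equation}
Constants, and the meaning of ``$L$ is large'', may depend on the fixed data. They never depend on $I$ or on the polynomial under consideration.

\subsection{A local Remez inequality}
Let $\RR(d,\gamma)$ be the family of intervals $I$ for which some polynomial $P$ of degree at most $dL$ satisfies
\begin{equation}\label{small}
\|P_I\|<e^{-\gamma L}\max_\T|P| .
\end{equation}

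\begin{lem}\label{remez}
If $0<2\pi d<T$ and $\gamma>0$, then $\RR(d,\gamma)$ is thin.
\end{lem}

\begin{proof}
There are $\sigma>\pi d$ and an admissible $\nu\neq0$ with $\hat\nu=0$ on $[-\sigma,\sigma]$. Put $K\nu(z)=\int d\nu(t)/(t-z)$. Replacing $\nu$ by $\bar\nu$ if necessary, we may assume that $K\nu\not\equiv0$ in the upper half-plane. Since $K\nu$ is bounded for $y>1/2$, the function
$$\omega(x)=\log^-|K\nu(x+i)|$$
belongs to $L^1(\Pi)$. It suffices to prove $\int_I\omega\,dx\ge c'L^2$, with $c'>0$, for $I\in\RR(d,\gamma)$ with $L$ large.

\emph{Step 1: a test function.} Fix $0<\eta<1/2$ so small that
$$\pi(d+\eta)+\eta\le\sigma,\qquad\eta\Big(\sigma+\log\frac1{2\eta}\Big)\le\frac\gamma2 .$$
Let $I=[u,u+L)$. Let $P$ satisfy \eqref{small}, with $\deg P=n\le dL$ and $\max_\T|P|=1$. Put $k=\lfloor\eta L\rfloor$ and
$$p(z)=e^{-\pi inz/L}P(e^{2\pi iz/L}),\qquad g(z)=p(z)\sin^k\frac{\pi(z-u)}L .$$
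The type of $g$ is at most $\sigma-\eta$, and $|g|$ is $L$-periodic. Let $M=\max_\R|g|=|g(x_0)|$, where $x_0\in I$.

There is a point $z_1$ with
$$|p(z_1)|\ge1,\qquad|\operatorname{Im}z_1|\le\eta L,\qquad\dist(z_1,u+L\Z)\ge\eta L .$$
To find it, start from a real point where $|p|=1$. If this point lies in a disc of radius $\eta L$ centered on $u+L\Z$, apply the maximum principle in that disc. Since $|\sin\pi w|\ge2\dist(w,\Z)$ for all $w\in\C$, we get $(2\eta)^k\le|g(z_1)|\le Me^{\sigma\eta L}$. Therefore $M\ge e^{-\gamma L/2}$.

The function $g$ has a zero of order at least $k$ at each endpoint $b$ of $I$. Taylor's formula and Bernstein's inequality give
$$|g(x)|\le M\frac{(\sigma|x-b|)^k}{k!}\le M\Big(\frac{e\sigma|x-b|}k\Big)^k .$$
Hence $x_0$ is at distance at least $\beta L$ from both endpoints, where $\beta=\eta/(2e\sigma)$. Put $j=\lfloor\eta\beta L/e\rfloor$ and
$$f(z)=\frac{g(z)}M\Big(\frac{\sin(\eta(z-x_0)/j)}{\eta(z-x_0)/j}\Big)^j .$$
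Then $f$ has type at most $\sigma$, $|f|\le1$ on $\R$, and $|f(x_0)|=1$. Off $I$ we have $|f|\le e^{-j}$, and on $I$ we have $|f|\le|P_I|/M$. So, for some $c>0$,
$$\|f\|\le e^{-j}\|1\|+e^{-\gamma L/2}\le e^{-cL}.$$

\emph{Step 2: the Cauchy integral is small near $x_0$.} As a function of $t$, the quotient $(f(t)-f(z))/(t-z)$ is square integrable and of type at most $\sigma$. By the theorems of Paley--Wiener and Fubini, its integral against $\nu$ vanishes. Thus $f(z)K\nu(z)=K(f\nu)(z)$, and $|f(x+i)K\nu(x+i)|\le C_\nu e^{-cL}$. For large $L$ this yields
\begin{equation}\label{omega}
\omega(x)\ge cL/2-\log^-|f(x+i)| .
\end{equation}
Apply \eqref{poisson} to $f(\cdot+i)$ at the point $x_0-i$. Since $\log|f(x+i)|\le\sigma$, we obtain
$$\int\frac{\log^-|f(x+i)|}{1+(x-x_0)^2}\,dx\le2\pi\sigma .$$
Let $\tau=\min(\beta,c/(8\pi\sigma))$, and integrate \eqref{omega} over $|x-x_0|\le\tau L$. When $\tau L\ge1$, the result is
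$$\int_I\omega\,dx\ge c\tau L^2-4\pi\sigma\tau^2L^2\ge c\tau L^2/2.\qedhere$$
\end{proof}

\subsection{From the Remez inequality to capacity}

\begin{lem}\label{fekete}
Let $d>0$ and $0<\gamma\le1/(4q)$. Let $I\notin\RR(d,\gamma)$ with $L$ large, and put $n=\lfloor dL\rfloor$. There are heavy arcs $\Gamma_0,\dots,\Gamma_n$ such that, for every choice of $z_j\in\Gamma_j$ and every $j$,
\begin{equation}\label{sep}
\min_{k\ne j}|z_j-z_k|\ge e^{-3\gamma L},\qquad\prod_{k\ne j}|z_j-z_k|\ge e^{-3\gamma L}.
\end{equation}
Moreover, $\capa E(I)\ge e^{-(1+4\gamma)/d}$.
\end{lem}

\begin{proof}
Write $E=E(I)$. If $\deg P\le n$, then by \eqref{heavy}
$$e^{-\gamma L}\max_\T|P|\le\|P_I\|\le\|1\|\sup_E|P|+2e^{-L/q}\max_\T|P| .$$
So $E\ne\emptyset$, and $\max_\T|P|\le Ce^{\gamma L}\max_E|P|$.

Choose $\zeta_0,\dots,\zeta_n\in E$ maximizing $\prod_{j<k}|\zeta_j-\zeta_k|$. Put $P_j(\zeta)=\prod_{k\ne j}(\zeta-\zeta_k)$ and $M_j=\max_\T|P_j|\ge1$. Then
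$$|P_j(\zeta_j)|=\max_E|P_j|\ge C^{-1}e^{-\gamma L}M_j .$$
Bernstein's inequality gives $|P_j(\zeta_j)|\le nM_j|\zeta_j-\zeta_k|$ for $k\ne j$. Hence, for large $L$, both $|P_j(\zeta_j)|$ and $|\zeta_j-\zeta_k|$ are at least $e^{-2\gamma L}$.

Let $\Gamma_j$ be a heavy arc containing $\zeta_j$. Since $2h\le e^{-2\gamma L}/(n+1)$ for large $L$, we have $|z_j-z_k|\ge\frac n{n+1}|\zeta_j-\zeta_k|$. This proves \eqref{sep}.

Let $\alpha_j$ be normalized arc length on $\Gamma_j$. Its energy is at most $\log(1/h)+2\le L+2$. By \eqref{sep}, the sum of its mutual energies with the other $\alpha_k$ is at most $3\gamma L$. So the energy of $(n+1)^{-1}\sum\alpha_j$ is at most
$$\frac{(1+3\gamma)L+2}{n+1}\le\frac{1+4\gamma}d.\qedhere$$
\end{proof}

\subsection{From capacity to monic polynomials}
Call $I$ \emph{$(d,A)$-rich} if $\|P_I\|\ge e^{-AL}$ for every monic $P$ of degree $\lfloor dL\rfloor$ with all zeros on $\T$.

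\begin{lem}\label{rich}
Let $0<d<d_1$. There is $A>0$ such that every $I$ with $L$ large and $\capa E(I)\ge e^{-1/d_1}$ is $(d,A)$-rich.
\end{lem}

\begin{proof}
Let $\alpha$ be the equilibrium measure of $E(I)$, and let $r=1-1/L$. We have
$$\iint\log\frac1{|z-rw|}\,d\alpha(z)\,d\alpha(w)=\sum_{k\ge1}\frac{r^k}k\Big|\int z^kd\alpha\Big|^2\ge0,$$
and therefore
$$\iint\log\frac{|z-rw|}{|z-w|}\,d\alpha(z)\,d\alpha(w)\le\frac1{d_1}.$$
On $\T\times\T$ we have $|z-rw|^2=(1-r)^2+r|z-w|^2$. So the last integrand is at least $-1/L$ everywhere, and at least $L-\log(8\pi L)$ where $|z-w|\le4h$. It follows that
$$(\alpha\times\alpha)\{|z-w|\le4h\}\le\frac{1+o(1)}{d_1L},\qquad L\to\infty .$$

Let $P$ be monic of degree $n=\lfloor dL\rfloor$, with zeros on $\T$. Let $Z\subset\T$ be the set of points within distance $2h$ of a zero. It is a disjoint union of at most $n$ Borel sets $Z_j$ of diameter at most $4h$. Hence
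$$\alpha(Z)^2\le n\sum\alpha(Z_j)^2\le(1+o(1))\,d/d_1 .$$
So $\alpha(Z)\le1-2\beta$ for large $L$, where $\beta>0$ depends only on $d/d_1$.

Frostman's theorem gives $\int\log|P|\,d\alpha\ge-n/d_1\ge-L$. Also $|P|\le2^n\le e^{dL}$ on $\T$. Thus $\int\log^-|P|\,d\alpha\le(1+d)L$. By Chebyshev's inequality there is $z_0\in E(I)\setminus Z$ with $|P(z_0)|\ge e^{-(1+d)L/\beta}$.

On a heavy arc containing $z_0$, each linear factor of $P$ is at least half as large in modulus as it is at $z_0$. By \eqref{heavy} we may take $A=(1+d)/\beta+d+2$.
\end{proof}

\subsection{A regular partition}

\begin{lem}\label{part}
Let $\FF$ be negligible, $0<\theta\le1/8$ and $L_0\ge1$. There are a $\theta$-Lipschitz function $\ell\in L^1(\Pi)$ with $\ell(x)\ge\sqrt{L_0^2+|x|}$, and a short partition of $\R$ into dyadic intervals $I_k$, such that
\begin{equation}\label{ell}
|I_k|/4\le\ell<|I_k|\quad\text{on }I_k ,
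\end{equation}
and only finitely many $I_k$ belong to $\FF$.
\end{lem}

\begin{proof}
We may assume that $L_0\ge1/\theta$. Let $\ell$ be the supremum of $\sqrt{L_0^2+|x|}$ and of the functions
$$\big(|I|-\theta\dist(x,I)\big)_+,\qquad I\in\FF'.$$
Since $S(\FF')<\infty$, all but finitely many $I\in\FF'$ satisfy $|I|\le\theta\dist(0,I)/2$. For such $I$, the integral of the displayed function against $\Pi$ is at most $Cs(I)/\theta$. So $\ell$ belongs to $L^1(\Pi)$, and it is finite and $\theta$-Lipschitz.

Let $I_k$ be the maximal dyadic intervals with $|I_k|\le4\inf_{I_k}\ell$. They partition $\R$. The parent of $I_k$ violates this inequality, so $2|I_k|>4(\ell(x)-2\theta|I_k|)$ for $x\in I_k$. This proves \eqref{ell}, which shows that the partition is thin, hence short.

Since $\ell\ge|I|$ on each $I\in\FF'$, no $I_k$ belongs to $\FF'$. Finally, $|I_k|\le4\ell(0)+\dist(0,I_k)/2$. So $|I_k|\le\dist(0,I_k)$ for all but finitely many $k$.
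\end{proof}

\subsection{Construction of a measure with a spectral gap}

\begin{lem}\label{build}
In setting {\rm(W)}, let $d,A>0$, and suppose that the intervals that are not $(d,A)$-rich form a negligible family. Then for all $0<a<2\pi d$ and $s>0$ there is $\nu\ne0$ with $\int W^sd|\nu|<\infty$ and $\hat\nu=0$ on $[0,a]$.
\end{lem}

\begin{proof}
Put $\sigma=a/2$. Choose $\sigma_1$, $d'$ and an integer $N\ge1$ with
$$\sigma<\sigma_1,\qquad d'<d,\qquad\sigma_1\kappa^2\le\pi d',\qquad\text{where }\kappa=\frac{2N+1}{2N-1}.$$
Put $A_1=A+2d+1$. Choose $0<\eta<1/2$ with $4A_1\le(d-d')\log(1/\eta)$. Apply Lemma~\ref{part} to the family of intervals that are not rich, with $\theta=1/(100N)$ and $L_0=\max(4/(d-d'),2/\eta)$. The finitely many $I_k$ that are not rich will be called \emph{exceptional}.

\emph{Step 1: the points.} Let $I=I_k$ be rich, $n=\lfloor dL\rfloor$, and
$$Y=\{x\in I:\ W(x)\le e^{(A+d+1)L}\}.$$
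If $P$ is monic of degree $n$ with zeros on $\T$, then $|P_I|/W\le e^{-(A+1)L}$ off $Y$. Therefore $\sup_Y|P_I|\ge e^{-AL}$. In particular, $Y$ has more than $n$ points.

Choose $x_0,\dots,x_n\in Y$ whose images $\zeta_j\in\T$ make $\prod_{j<l}|\zeta_j-\zeta_l|$ at least half of its supremum. Then $\prod_{l\ne j}|\zeta_j-\zeta_l|\ge e^{-AL}/2$ for each $j$. If $I$ is exceptional, take instead $n+1$ points with equally spaced images; they satisfy the same bound. Since $|\zeta_j-\zeta_l|\le2\pi|x_j-x_l|/L$, in both cases
\begin{equation}\label{prod}
\prod_{l\ne j}\frac{|x_j-x_l|}L\ge e^{-A_1L}\qquad\text{for each }j .
\end{equation}

All factors in \eqref{prod} are at most $1$, so the inequality survives deletion of points. For the same reason, if $m\ge1$ of the points lie in an interval of length $\eta L$, then $\eta^{m-1}\ge e^{-A_1L}$. Delete the points within distance $\eta L$ of the endpoints of $I$. Their number is at most $2+(d-d')L/2\le(d-d')L$. The remaining set $\Lambda_k$ satisfies
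$$d'|I_k|\le\#\Lambda_k\le(d+1)|I_k|,\qquad\dist(\Lambda_k,\R\setminus I_k)\ge\eta|I_k|\ge2 .$$
Put $\Lambda=\bigcup\Lambda_k$. It has $O(r)$ points in $[-r,r]$.

\emph{Step 2: a meromorphic function with poles in $\Lambda$.} Let $c_k$ be the center of $I_k$, and let $D_k$ be the disc $|z-c_k|<N|I_k|$. Suppose that $D_k$ comes within distance $1$ of a point $z=x+iy$. Then $|\ell(x)-\ell(c_k)|\le|I_k|/50$, and \eqref{ell} gives
\begin{equation}\label{overlap}
\ell(x)/2\le|I_k|\le5\ell(x),\qquad|z-c_k|\le6N\ell(x).
\end{equation}
So the number of such $k$ is bounded independently of $z$. There are none if $|y|>6N\ell(x)$.

For $t\in I_k$, let $g_k(\cdot,t)$ be the Green function of $D_k$ with pole $t$, extended by zero. Then
$$\frac1{2\pi}\Delta g_k(\cdot,t)=m_{k,t}-\delta_t ,$$
where $m_{k,t}$ is harmonic measure on $\partial D_k$. Its density with respect to normalized arc length lies between $1/\kappa$ and $\kappa$. Define
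$$V(z)=-\sigma_1|y|+\sum_k\Big(\sum_{\lambda\in\Lambda_k}g_k(z,\lambda)-\frac{\sigma_1}\pi\int_{I_k}g_k(z,t)\,dt\Big).$$
The sum is locally finite. The measure $\frac1{2\pi}\Delta(\sigma_1|y|)$ is $\frac{\sigma_1}\pi\,dt$ on $\R$, and it cancels against the integral terms. Thus
$$\frac1{2\pi}\Delta V+\sum_{\lambda\in\Lambda}\delta_\lambda=\sum_k\Big(\sum_{\lambda\in\Lambda_k}m_{k,\lambda}-\frac{\sigma_1}\pi\int_{I_k}m_{k,t}\,dt\Big)\ge0 ,$$
because $d'/\kappa\ge\kappa\sigma_1/\pi$.

Let $F$ be any entire function with simple zeros exactly at $\Lambda$. Then $V+\log|F|$ extends to a continuous subharmonic function. Let $G$ be given by H\"ormander's theorem for this function, and put $R=G/F$. Then $R\not\equiv0$, its poles are simple and lie in $\Lambda$, and
\begin{equation}\label{L2}
\int_\C|R|^2e^{-2V}(1+|z|^2)^{-3}\,dx\,dy<\infty .
\end{equation}

\emph{Step 3: estimates for $R$.} Green functions are nonnegative, and the explicit formula for a disc gives
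\begin{equation}\label{Vup}
V(z)\le-\sigma_1|y|+\sum_{k:\,z\in D_k}\ \sum_{\lambda\in\Lambda_k}\log\frac{2N|I_k|}{|z-\lambda|}.
\end{equation}

Let $x$ be an endpoint of the partition. The unit disc about $z=x+iy$ is at distance at least $\eta|I_k|/2$ from $\Lambda_k$, for every $k$. So on this disc each logarithm in \eqref{Vup} is at most $\log(4N/\eta)$. By \eqref{overlap}, \eqref{L2} and the mean value inequality, there is a constant $A_2$ with
\begin{equation}\label{R1}
|R(z)|\le C(1+|z|)^3e^{-\sigma_1|y|+A_2\ell(x)}\qquad(x\text{ an endpoint}).
\end{equation}
In the same way, for every $x$,
\begin{equation}\label{R2}
|R(z)|\le C(1+|z|)^3e^{-\sigma_1|y|}\qquad(|y|>6N\ell(x)).
\end{equation}

Next let $\lambda\in\Lambda_k$ and $\rho=e^{-A_1|I_k|}$. By Step 1, all other points $\lambda'$ of $\Lambda$ are at distance at least $\rho$ from $\lambda$. Hence $|z-\lambda'|\ge|\lambda-\lambda'|/2$ on the annulus $Q=\{\rho/4\le|z-\lambda|\le\rho/2\}$. By \eqref{prod}, the set $\Lambda_k$ contributes to \eqref{Vup} on $Q$ at most
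$$\#\Lambda_k\log(4N)+A_1|I_k|+\log(8N|I_k|/\rho).$$
Any other set $\Lambda_j$ contributes at most $\#\Lambda_j\log(4N/\eta)$. By \eqref{overlap}, $V\le A_3\ell(\lambda)$ on $Q$ for a constant $A_3$. Average the integral formula for the residue over the circles in $Q$ and apply the Cauchy--Schwarz inequality. With \eqref{L2} this gives
\begin{equation}\label{res}
|\Res_\lambda R|\le2\|R\|_{L^2(Q)}\le C(1+|\lambda|)^3e^{A_3\ell(\lambda)} .
\end{equation}

\emph{Step 4: the multiplier.} Put $\varepsilon=(\sigma_1-\sigma)/2$ and
$$A_4=4(A_2+1)+A_3+4s(A+d+1).$$
The multiplier theorem provides $B\not\equiv0$ of type at most $\varepsilon$ with $|B|\le e^{-A_4\ell}$ on $\R$. Then $|B(z)|\le e^{\varepsilon|y|}$ everywhere. If $|y|\le6N\ell(x)$, then $\ell\ge\ell(x)/2$ on $[x-|y|,x+|y|]$. This segment has harmonic measure $1/2$ at $z$, so \eqref{poisson} gives
$$|B(z)|\le e^{\varepsilon|y|-A_4\ell(x)/4}\qquad(|y|\le6N\ell(x)).$$

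Let $H=pBR$, where $p\not\equiv0$ is a polynomial vanishing at the points of $\Lambda$ in the exceptional intervals. By \eqref{R1} and \eqref{R2}, there are $c,C>0$ such that
\begin{equation}\label{H}
|H(z)e^{itz}|\le C(1+|z|)^Ce^{-c|y|-c\ell(x)},\qquad-\sigma\le t\le\sigma,
\end{equation}
whenever $x$ is an endpoint of the partition or $|y|>6N\ell(x)$.

Define $\nu_0=\sum_{\lambda\in\Lambda}(\Res_\lambda H)\,\delta_\lambda$. It has no mass in the exceptional intervals. At the other points of $\Lambda$ we have $W(\lambda)\le e^{4(A+d+1)\ell(\lambda)}$. So \eqref{res} gives
$$W(\lambda)^s|\Res_\lambda H|\le C(1+|\lambda|)^Ce^{-\ell(\lambda)}.$$
Since $\ell(x)\ge\sqrt{|x|}$, it follows that $\int W^sd|\nu_0|<\infty$.

Integrate $H(z)e^{itz}$ over rectangles whose vertical sides pass through endpoints of the partition. Send first the horizontal sides and then the vertical sides to infinity. By \eqref{H} the integrals tend to zero, so $\hat\nu_0=0$ on $[-\sigma,\sigma]$. If $\nu_0$ were zero, then $H$ would be entire, and Cauchy's formula on the same rectangles would give $H\equiv0$, which is false. The measure $\nu=e^{-i\sigma x}\nu_0$ has all the required properties.
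\end{proof}

\subsection{Return to $L^r(\mu)$}

\begin{lem}\label{back}
In setting {\rm(M)}, let $d,A>0$, and suppose that the intervals that are not $(d,A)$-rich form a negligible family. Then $T^{(r)}_\mu\ge2\pi d$ for every $0<r<\infty$.
\end{lem}

\begin{proof}
We use Bakan's construction. Suppose that $\EE_a$ is complete in $L^r(\mu)$ for some $a<2\pi d$. Let $\varphi_1,\varphi_2,\dots$ be the exponentials with rational frequencies. For $j,k\ge1$ choose $f_{jk}$ in the linear span of $\EE_a$ with $\int|f_{jk}-\varphi_j|^rd\mu\le2^{-j-k}k^{-r}$. Put
$$W_0=\Big(1+\sum_{j,k}k^r|f_{jk}-\varphi_j|^r\Big)^{1/r}.$$
Then $W_0\in L^r(\mu)$, and $|f_{jk}-\varphi_j|\le W_0/k$ everywhere. If $\int W_0\,d|\nu|<\infty$ and $\hat\nu=0$ on $[0,a]$, then $\nu$ annihilates every $\varphi_j$. Hence $\nu=0$.

On the other hand, $W=W_0^{r/q}$ belongs to $L^q(\mu)$, and
$$\|P_I\|_{L^q(\mu)}\le\|W\|_{L^q(\mu)}\sup_\R|P_I|/W .$$
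So there is $A'$ such that every $(d,A)$-rich interval of setting (M) is $(d,A')$-rich for $W$. Lemma~\ref{build} with $s=q/r$ gives a nonzero $\nu$ of the kind just excluded.
\end{proof}

\section{Proofs of main results}\label{proofs}

\subsection{Proof of Theorems \ref{main} and \ref{bern}}
In either setting let $\FF_d=\{I:\capa E(I)<e^{-1/d}\}$, and put
$$D=\sup\{d:\ \FF_d\text{ is negligible}\}.$$

I) Let $2\pi d<T$. Choose $d_1$ with $d<d_1<T/2\pi$, and then $0<\gamma\le1/(4q)$ with $(1+4\gamma)/d_1\le1/d$. By Lemma~\ref{fekete}, every $I\in\FF_d$ of large length belongs to $\RR(d_1,\gamma)$. By Lemma~\ref{remez}, $\FF_d$ is thin. Lemma~\ref{thin} now gives (i), with $T$ in place of $T_\mu$, and also $T\le2\pi D$.

II) Let $\FF_{d_1}$ be negligible and let $d<d_1$. By Lemma~\ref{rich}, there is $A$ for which the intervals that are not $(d,A)$-rich form a negligible family. In setting (W), Lemma~\ref{build} with $s=1$ gives $T_W\ge2\pi d$. In setting (M), Lemma~\ref{back} gives $T_\mu^{(r)}\ge2\pi d$ for every $r>0$.

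Thus $T=2\pi D$. For $2\pi d>T$ the family $\FF_d$ is not negligible, so (ii) follows from Lemma~\ref{thin}.

In setting (M) the number $D$ does not depend on $q$. Therefore $T^{(q)}_\mu=T_\mu$ for $1\le q<\infty$. For $r<1$, completeness in $L^1(\mu)$ implies completeness in $L^r(\mu)$. Hence $2\pi D\le T^{(r)}_\mu\le T^{(1)}_\mu=2\pi D$. \qed

\subsection{Proof of Theorem \ref{toep}}
We use setting (M) with $q=2$, and $\FF_d$ now denotes the family of Theorem~\ref{toep}.

Let $2\pi d<T_\mu$ and $\gamma=1/(2d+2)$. If $I\notin\RR(d,\gamma)$, then $e_j(I)\ge e^{-2\gamma L}$ for all $j\le dL$. By \eqref{gram}, $\Delta_{\lfloor dL\rfloor}(I)\ge e^{-L^2}$. So $\FF_d\subset\RR(d,\gamma)$, and (i) follows from Lemmas~\ref{remez} and~\ref{thin}.

For (ii) it suffices to show that $T_\mu\ge2\pi d_1$ whenever $\FF_{d_1}$ is negligible. Let $d<d_1$, $I\notin\FF_{d_1}$, $n=\lfloor dL\rfloor$ and $n_1=\lfloor d_1L\rfloor$. Put $C=\max(1,\mu(\R))$. By \eqref{gram} and the monotonicity of the Szeg\H o minima,
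$$e^{-L^2}\le C^{n}\,e_n(I)^{n_1-n+1},\qquad n_1-n+1\ge(d_1-d)L .$$
Hence $\log e_n(I)\ge-(L+d\log C)/(d_1-d)$. So $I$ is $(d,A)$-rich, with $A$ independent of $I$. Lemma~\ref{back} gives $T_\mu\ge2\pi d$, and we let $d\to d_1$. \qed

\subsection{Proof of Theorem \ref{cells}}
We use setting (M) with $q=2$ and $\gamma=1/8$. Apply Lemma~\ref{part} to the thin family $\RR(d,\gamma)$. The resulting short partition has $|I_k|\to\infty$. For all but finitely many $I=I_k$, Lemma~\ref{fekete} provides $\lfloor dL\rfloor+1$ heavy cells. By \eqref{sep}, any points $x_j$, one from each of these cells, satisfy
\begin{equation}\label{last}
\min_{l\ne j}|x_j-x_l|\ge\frac{Le^{-L/2}}{2\pi},\qquad\prod_{l\ne j}\frac{|x_j-x_l|}L\ge e^{-(2d+1)L}.
\end{equation}
In each $I_k$ discard the leftmost and the rightmost of these cells. Discard also all cells in the finitely many $I_k$ whose length is not large. Enumerate the remaining cells from left to right as $J_n$, and choose any $\lambda_n\in J_n$.

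In the notation of Section~\ref{uniform}, $m_k=d|I_k|+O(1)$. By \eqref{last}, the expression in parentheses in the definition of a uniform sequence is $O(|I_k|^2)$. So $\{\lambda_n\}$ is $d$-uniform, and $|\lambda_n|\sim|n|/d$. Since $\log\mu(J_n)\ge-2|I_k|$ for $J_n\subset I_k$, the shortness of the partition gives
$$\sum\frac{\log\mu(J_n)}{1+n^2}>-\infty .$$

The discarded cells separate the points lying in different intervals $I_k$. So the distance from a point $\lambda_n\in I=I_k$ to all other points is at least $Le^{-L/2}/2\pi$. The length of $J_n$ is at most $Le^{-L}$. Hence $J_n\subset\lambda_n^*$.

It follows that the right-hand side of \eqref{star} is at least $T_\mu$. The opposite inequality is proved in \cite[Section 5]{FR}, and that part of the argument does not use $T_\mu<\infty$. \qed

\end{document}
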